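# Dimensional Crossover in an Exactly Solved Model of Anisotropic KPZ Growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the two-time height variance of the stationary Gates–Westcott surface on a cylinder of any circumference $N\le\infty$. Along the characteristic it equals $(2\pi^2)^{-1}\ln t$, on average over time, until $t\approx N^2$. Afterwards it equals $(t/N^2)^{2/3}$ up to logarithmic factors. The dynamic exponent thus takes the value $2$ predicted by Wolf and then crosses over to $3/2$. The proof combines the FKG inequality with a regularity estimate for free fermions between random boundary states.

## I. Introduction

A surface that grows with a slope dependent velocity $v({\bf u})$ transports its fluctuations along the characteristics of $\partial_th=v(\nabla h)$. In the comoving frame the fluctuations are modelled by the KPZ equation [1]
$$\partial_th=\tfrac12\sum_{i,j}\partial_i\partial_jv\;\partial_ih\,\partial_jh+\nu\Delta h+\text{noise}.\tag{1}$$
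For a saddle-shaped $v$, Wolf [2] predicted logarithmic roughness and the dynamic exponent $z=2$. On a substrate of width $N$ this regime should end when the correlation length reaches $N$, and one-dimensional KPZ scaling should take over. Carrasco and Oliveira [3] observed such crossovers numerically in other universality classes.

Prähofer and Spohn [4] confirmed the static half of Wolf's prediction for the model of Gates and Westcott [5]. They found a saddle-shaped velocity and the equal-time variance $\pi^{-2}\ln r$ at distance $r$. Their fermionic method does not reach time-like separations, where Lerouvillois [6] later proved an upper bound of order $\ln t$. For related dimer dynamics one knows logarithmic upper bounds [7] and Gaussian free field limits along space-like directions [8]. The exponent $z=2$ has been obtained in a Gaussian limit [9] and, with logarithmic corrections, for a regularization of (1) [10].

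For a single step the model is polynuclear growth, whose $t^{2/3}$ variance is classical [11, 12]. The coupling proof of that law, including its recent extension [13], uses product invariant measures and a convex local rule. Neither is available when several steps block each other.

We show that the variance of the height increment along the characteristic is
$$W\simeq\frac1{2\pi^2}\ln t\quad(t\ll N^2),\qquad W=\Big(\frac t{N^2}\Big)^{2/3}(\ln t)^{O(1)}\quad(t\ge N^2),\tag{2}$$
uniformly in $N$. The Theorem in Section V is the precise statement. It includes the plane $N=\infty$ and points off the characteristic. The first law in (2) is proved in a time averaged sense, the second for every large $t$.

We now define the model, in the rotated frame of [4, 6]. Let $N\ge3$, let $J$ be odd, and put $\rho=J/N$. A *column* is a function $\lambda:\mathbb Z\to\mathbb Z$ with
$$n_x=\lambda(x-1)-\lambda(x)\in\{0,1\},\qquad\lambda(x+N)=\lambda(x)-J .$$
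The occupation numbers $n_x$ mark the $J$ steps, and $|\lambda|=\sum_{x=1}^N\lambda(x)$ is the volume. To add a *box* in row $x$ is to raise $\lambda$ by one on $x+N\mathbb Z$. This is allowed if $n_x(1-n_{x+1})=1$.

The surface at time $t$ consists of columns $\lambda(\tau,t)=h(\cdot,\tau,t)$, $\tau\in\mathbb R$. As $\tau$ increases, a box is added at each kink and removed at each antikink. Kinks move with velocity $-1$ and antikinks with velocity $+1$, and they annihilate when they meet in a row. Each row carries a Poisson process of intensity $2$ in $(\tau,t)$. At its points a kink–antikink pair is created if a box may be added. Only height differences are observed.

Section II constructs the stationary process. Section III estimates how the local growth rate depends on distant columns. Section IV turns this estimate into a bound on time correlations, and Section V derives (2).

Throughout, $\rho\in[\rho_0,1-\rho_0]$ for a fixed $\rho_0>0$. The positive constants $c,C$ depend only on $\rho_0$, and $t$ exceeds a large constant $t_0(\rho_0)$. We put $L=\ln(N+t)$. A quantity is *moderate* if it is $O(e^{CL})$ and *negligible* if it is $O(e^{-cL^2})$. All lengths $\ell$ below, and their inverses, are moderate.

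## II. Steady state

### A. Space-like paths

Let $U(\lambda,\lambda')=1$ if $\lambda'$ is $\lambda$ plus one box, and $0$ otherwise. Let $D=U^T$. The number $d(\lambda)$ of addable boxes equals the number of removable ones, and $UD=DU$.

On occupation numbers, $U$ is the hopping operator of $J$ free fermions on a ring. Its eigenvalues are $z_S=\sum_{p\in S}e^{ip}$, where $S$ is a set of $J$ momenta in $\frac{2\pi}N\mathbb Z$ modulo $2\pi$. The Fermi sea $|p|<k_F=\pi\rho$ has a positive normalized wave function $\psi$, with
$$U\psi=D\psi=A\psi,\qquad A=\frac{\sin k_F}{\sin(\pi/N)}\asymp N .$$

Put $\tau_\pm=\tau\pm t$, and call a path space-like if both coordinates are nondecreasing on it. Along such a path consider the Markov chain with initial law $\psi^2$ and jump intensity
$$\frac{\psi(\lambda')}{\psi(\lambda)}\big(U(\lambda,\lambda')\,d\tau_++D(\lambda,\lambda')\,d\tau_-\big).\tag{3}$$
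Its kinks and antikinks form independent Poisson processes of intensities $A\,d\tau_\pm$, independent of the past of the chain.

Take two space-like paths with common endpoints. Run (3) on the lower path and let the surface grow up to the upper one. The world lines of kinks and antikinks are segments, each with one constant coordinate $\tau_+$ or $\tau_-$. With respect to Lebesgue measure on these coordinates, a history has density
$$\psi(\lambda_{\rm left})\,\psi(\lambda_{\rm right})\,e^{-A(\Delta\tau_++\Delta\tau_-)}\exp\Big(-\iint d(\lambda)\,d\tau_+d\tau_-\Big).$$
This expression is symmetric between the two paths. So the upper path again carries the chain (3), and in reversed time annihilations occur with intensity $2$ wherever a box is removable. This is the cylindrical form of the Burke property [12, 14].

By consistency we obtain a stationary field on the whole $(\tau,t)$ plane. At fixed time it is the untilted steady state of [4, 5].

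The map $\tau_\pm\mapsto e^{\pm\vartheta}\tau_\pm$ preserves the dynamics and multiplies the kink and antikink weights by $e^{\pm\vartheta}$. It produces the tilted states of [4], so it suffices to treat $\vartheta=0$. For the column volume $V(\tau,t)=|\lambda(\tau,t)|$ it gives
$$\mathbb E_\vartheta[V(0,t)-V(0,0)]=2At\cosh\vartheta.\tag{4}$$

Time reversal also yields a linear equation for $h$. The distribution $(\partial_t^2-\partial_\tau^2)h$ has mass $2$ at each creation and $-2$ at each annihilation. The forward compensator of creations is $2n_x(1-n_{x+1})$, and the backward compensator of annihilations is $2(1-n_x)n_{x+1}$. Their difference is $2\Delta_xh$, where $\Delta_x$ is the lattice Laplacian. Hence
$$(\partial_t^2-\partial_\tau^2-4\Delta_x)h=2(\mathcal M-\mathcal M^*).\tag{5}$$
Here $\mathcal M$ and $\mathcal M^*$ are forward and backward martingale noises. Tested against a function $g$, each has variance at most $2\|g\|_2^2$. Pairing the two martingales is in the spirit of the Itô trick [15].

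### B. Monotonicity

Columns form a distributive lattice, and growth with common Poisson points preserves the order of surfaces [6].

A function $F\ge0$ on a sublattice of $\mathbb Z^n$ is MTP$_2$ if $F(a\vee b)F(a\wedge b)\ge F(a)F(b)$. We use three standard facts [16]. Products, marginals and limits of MTP$_2$ functions are MTP$_2$. Under an MTP$_2$ law, increasing functions are positively correlated (FKG). Their conditional expectations increase with the conditioning coordinates.

The kernel $e^{sU}$ is the limit of the $n$th powers of $(s/n)^{|b|-|a|}1_{a\le b}$. Therefore $e^{sU}$, $e^{sD}$ and $Z_s=e^{s(U+D)}$ are MTP$_2$. So is $\psi(a)\propto\lim_{s\to\infty}e^{-2As}\sum_bZ_s(a,b)$, and hence so is the law of finitely many columns at time $0$ given one of them.

Given the columns $a,b$ at the ends of an interval of length $2\ell$, the surface inside is a bridge with partition function $Z_{2\ell}(a,b)$. It is stochastically increasing in $(a,b)$. Since $UD=DU$, the positions of its kinks and antikinks, given their numbers, are independent and uniform. Thus
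$$\mathbb E\big[\,|\lambda(\sigma)|\ \big|\ a,b\,\big]\ \text{ is linear in }\sigma,\tag{6}$$
and the density $e_\ell(a,b)$ of jumps is constant along the interval. Moreover,
$$e_\ell\ \text{ changes by at most }1/(2\ell)\text{ when a box is added to }a\text{ or }b.\tag{7}$$

To prove (7), let $m$ be the mean number of kinks. The intermediate column in $Z_{2\ell}=e^{2\ell U}e^{2\ell D}$ has mean volume $|a|+m$. In the opposite factorization it has mean volume $|b|-m$. Both increase with $a$. So adding a box to $a$ changes $m$ by an amount in $[-1,0]$, and changes $2\ell e_\ell=2m-|b|+|a|$ by at most $1$. The case of $b$ is symmetric.

### C. The column volume

Put $\mathcal V_s(\tau)=\operatorname{Var}[V(0,s)-V(\tau,0)]$ for $s\ge0$. This function is even in $\tau$, and by (3) it equals $2A|\tau|$ for $|\tau|\ge s$.

For an interval $I=(\tau_1,\tau_2)$, let $\mathcal F_I$ be generated by all height differences at time $0$ outside $I$. When we condition on $\mathcal F_I$, we measure heights from a point outside $I$. For $\sigma=(1-\alpha)\tau_1+\alpha\tau_2\in I$, (6) and polarization give
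$$\mathbb E\operatorname{Cov}\big(V(0,s),V(\sigma,0)\mid\mathcal F_I\big)=\tfrac12\big[(1-\alpha)\mathcal V_s(\tau_1)+\alpha\mathcal V_s(\tau_2)-\mathcal V_s(\sigma)\big].$$
The left side is nonnegative by FKG, so $\mathcal V_s$ is convex. Hence $S_s=\mathcal V_s''/4A$ is a symmetric probability measure on $[-s,s]$, and
$$\mathcal V_s(\tau)=2A\int|\tau-\sigma|\,S_s(d\sigma),\tag{8}$$
$$\mathbb E\operatorname{Cov}\big(V(0,s),V(\sigma,0)\mid\mathcal F_I\big)\le\tfrac12A|I|\,S_s(I).\tag{9}$$
The measure $S_s$ plays the role of the law of the second class particle in [12].

## III. Fermi liquid with random boundary states

Let $\mathcal N_x(d\tau)$ count the kinks and antikinks in row $x$, so that $\mathcal N_x=\partial_th(x,\cdot)$. For lattice momenta $|k|\le k_0=\pi\rho_0$ define
$$w_k(d\tau)=\sum_{x=1}^Ne^{-ikx}\Big[\mathcal N_x(d\tau)-\frac{2A}Nd\tau-\cos k_F\,(n_x+n_{x+1}-2\rho)\,d\tau\Big].$$
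With $\hat h_k=\sum_xe^{-ikx}(h(x)+\rho x)$ and $v_c=2\cos k_F$, we have
$$w_0=\partial_tV-2A,\qquad w_k=(\partial_t+iv_c\sin k)\hat h_k\quad(k\ne0).\tag{10}$$
Thus $v_c$ is the characteristic velocity, and $w_k$ is the growth rate with its linear part removed.

Let $f_\ell(a,b)$ be the conditional mean density of $w_k$ at the midpoint of an interval of length $2\ell$ with end columns $a,b$. Call a function of $(a,b)$ *$\theta$-regular* if there is a set of good pairs, whose complement has negligible probability, such that the function changes by at most $\theta$ between good pairs that differ by one box.

For $k=0$ we have $f_\ell=e_\ell-2A$, which is $1/(2\ell)$-regular by (7). The main estimate gains a second power of $1/\ell$.

### A. Intervals shorter than the circumference

**Lemma 1.** *Let $N\ge L^{20}$ and $\ell\le N/L^3$. Then $f_\ell$ is $C(1+L^2/\ell)$-regular. If also $\ell\ge L^{11}$, it is $CL^{12}/\ell^2$-regular.*

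*Proof. Step 1: passing to occupation numbers.* Conditioning only on the occupation numbers of $a$ and $b$ mixes the bridges from $a$ to $b+j$, $j\in\mathbb Z$, with certain probabilities $\pi_j$. This changes the conditional mean of any occupation number, kink density or antikink density by at most
$$\sum_{j\neq0}\pi_j\big(1+e_\ell(a,b)+e_\ell(a,b+j)\big).\tag{11}$$

The volume difference $|b|-|a|$ is a difference of two Poisson variables of mean $2A\ell$. Its modulus reaches $N/2$ with probability at most $2e^{-cL^3}$. Of any two distinct lifts $b+j$, at least one has this property. Since $e_\ell$ has moderate moments, the mean of (11) is at most $e^{-cL^3}$. We require of a good pair that (11) be at most $e^{-L^2}$.

*Step 2: a crude bound on the propagator.* Let $\chi_x^\dagger,\chi_x$ be the Fermi operators, and let $\varepsilon$ be the one-particle operator with symbol $\varepsilon_p=2\cos p-2\cos k_F$. Put
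$$H=\sum_p\varepsilon_p\chi_p^\dagger\chi_p-\sum_{|p|<k_F}\varepsilon_p,\qquad K(x,y)=\frac{\langle b|e^{\ell H}\chi_y^\dagger\chi_xe^{\ell H}|a\rangle}{\langle b|e^{2\ell H}|a\rangle}.$$
Commuting the two Fermi operators to the ends of the interval gives the four matrices
$$e^{\ell\varepsilon}Ke^{-\ell\varepsilon},\quad e^{-\ell\varepsilon}Ke^{\ell\varepsilon},\quad e^{-\ell\varepsilon}Ke^{-\ell\varepsilon},\quad e^{\ell\varepsilon}(1-K)e^{\ell\varepsilon}.\tag{12}$$
Their numerators are the matrix elements of $\chi_y^\dagger\chi_xe^{2\ell H}$, $e^{2\ell H}\chi_y^\dagger\chi_x$, $\chi_y^\dagger e^{2\ell H}\chi_x$ and $\chi_xe^{2\ell H}\chi_y^\dagger$.

These operators have norm at most $1$ even after all their entries are replaced by absolute values. Indeed, the top eigenvalue of symmetric hopping for $J\pm1$ hard core particles is
$$\frac{2\sin(k_F\pm\pi/N)}{\sin(\pi/N)}\le2A\pm2\cos k_F .$$
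The occupation numbers of $(a,b)$ have probability $\psi(a)\psi(b)\langle b|e^{2\ell H}|a\rangle$, which cancels the denominator. So every entry in (12) has mean modulus at most $1$. We also require of a good pair that all these entries have modulus at most $e^{L^2}$. Both requirements fail with negligible probability.

*Step 3: adding a box.* Compare good pairs $(a,b)$ and $(a',b)$, where $a'$ has one more box, and write $\delta$ for differences. Changes of $b$ are symmetric.

Let $\Phi_a$ be the $N\times J$ matrix formed by the columns of $e^{\ell\varepsilon}$ at the occupied sites of $a$. Then $K=\Phi_a(\Phi_b^T\Phi_a)^{-1}\Phi_b^T$. The two projections $K$ have the same null space, and their ranges share $J-1$ dimensions. Hence $\delta K=uv^T$ with real vectors $u,v$. By (12) these can be normalized so that
$$\|e^{\ell|\varepsilon|}u\|_2,\ \|e^{\ell|\varepsilon|}v\|_2\le e^{L^2}.\tag{13}$$

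Put $u_\sigma=e^{\sigma\varepsilon}u$ and $v_\sigma=e^{-\sigma\varepsilon}v$, with $\sigma$ measured from the midpoint. Up to negligible errors, the occupation, kink and antikink densities at $(x,\sigma)$ change by
$$u_\sigma(x)v_\sigma(x),\qquad u_\sigma(x)v_\sigma(x+1),\qquad u_\sigma(x+1)v_\sigma(x).$$
Let $j_\sigma(x)$ be the second expression minus the third.

By monotonicity and (6), the change of the mean height satisfies
$$\delta h\ge0,\qquad\sum_x\delta h(x,\sigma)\le1.\tag{14}$$
Up to negligible errors, $uv$ is a lattice gradient of $\delta h(\cdot,0)$ and $j_\sigma=\partial_\sigma\delta h$. In particular $\|uv\|_1\le3$.

By (13), $\|j_\sigma\|_1\le2e^{2L^2}$ for complex $|\sigma|\le\ell$. So on $[-\ell/2,\ell/2]$, $\delta h$ differs negligibly from an $\ell^1$-valued polynomial in $\sigma$ of degree $CL^2$ whose derivative at $0$ is $j_0$. Bernstein's inequality for polynomials and (14) give
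$$\|j_0\|_1\le CL^2/\ell.\tag{15}$$
The first claim now follows from
$$|u(x)v(x+1)|+|u(x+1)v(x)|\le|j_0(x)|+2\,|uv(x)\,uv(x+1)|^{1/2}.$$

*Step 4: localization at the Fermi points.* Let $\ell\ge L^{11}$. Discard from $u$ and $v$ the modes with $\ell|\varepsilon_p|>3L^2$. By (13), this changes all products negligibly. What remains has the form
$$u(x)=2\operatorname{Re}\big(e^{ik_Fx}\alpha(x)\big),\qquad v(x)=2\operatorname{Re}\big(e^{-ik_Fx}\beta(x)\big),$$
where $\alpha,\beta$ are exponential sums with frequencies of modulus at most $\kappa=CL^2/\ell$.

Each product splits into a slow part, with frequencies at most $2\kappa$, and a part with frequencies near $\pm2k_F$. The latter does not contribute at $|k|\le k_0$. Put
$$\mathcal R(x)=|\alpha(x)||\nabla\beta(x)|+|\nabla\alpha(x)||\beta(x)|+|\nabla(\alpha\beta)(x)|,$$
where $\nabla$ is the forward difference. The slow part of $uv$ is $2\operatorname{Re}\alpha\beta$. The slow part of $j_0$ is $4\sin k_F\operatorname{Im}\alpha\beta+O(\mathcal R)$. In the slow part of
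$$u(x)v(x+1)+u(x+1)v(x)-\cos k_F\,\big(uv(x)+uv(x+1)\big)$$
the leading terms cancel, leaving $O(\mathcal R)$. Thus $|\delta f_\ell|\le C\|\mathcal R\|_1$ up to a negligible error.

The slow part is extracted by convolution with a kernel of $\ell^1$ norm at most $C$, whose gradient has $\ell^1$ norm at most $C\kappa$. So (14) and (15) imply
$$\|\alpha\beta\|_1\le CL^2/\ell+C\|\mathcal R\|_1.\tag{16}$$

*Step 5: a polynomial inequality.* Cut the ring into arcs of length comparable to $\ell$. On each arc and its adjacent sites, $\alpha$ and $\beta$ are within $e^{-2L^2}$ of Taylor polynomials $P,Q$ of degree $n=CL^2$. Let $\|\cdot\|$ be the supremum over the arc, regarded as a real interval.

By Markov's inequality for polynomials, a polynomial of degree at most $2n$ exceeds half its maximum modulus on a subinterval of length $c\ell/n^2$. Applied to $PQ$, this gives
$$\ell\|PQ\|\le Cn^2\sum_{x\in\text{arc}}|PQ(x)|.$$
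Apply it also to $PQ/(x-\zeta)$, for a root $\zeta$ of $P$. The subinterval contains a point at distance at least $c\ell/2n^2$ from $\zeta$, so $\|PQ/(x-\zeta)\|\le Cn^2\ell^{-1}\|PQ\|$. Summing over the roots bounds $P'Q$, and iteration gives
$$\|P^{(i)}Q^{(j)}\|\le(Cn^3/\ell)^{i+j}\|PQ\|.$$

Expand the differences in $\mathcal R$ by Taylor's formula and sum over the arcs. This yields
$$\|\mathcal R\|_1\le CL^{10}\ell^{-1}\|\alpha\beta\|_1+\text{negligible}.$$
Since $\ell\ge L^{11}$, the last term of (16) can be absorbed. We conclude that $\|\mathcal R\|_1\le CL^{12}/\ell^2$. ∎

### B. Intervals longer than the circumference

The increment of $V$ over a distance $s$ has the law $p_s(m)=e^{-2As}I_m(2As)$. Put $\varphi_\ell(m)=\partial_s\ln p_s(m)|_{s=2\ell}$. We regard $\varphi_\ell$ as a function of $(a,b)$ through $m=|b|-|a|$.

**Lemma 2.** *For $\ell\ge NL^3$, the norm $\|f_\ell-1_{k=0}\,\varphi_\ell\|_2$ is negligible. Moreover $\|\varphi_\ell\|_2\le C/\ell$, and $\varphi_\ell$ is $CLN^{-1/2}\ell^{-3/2}$-regular.*

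*Proof.* The $N$ translates of the Fermi sea have $|z_S|=A$ and wave functions $\psi(\lambda)e^{2\pi ij|\lambda|/N}$. For any other $S$, let $\phi=\arg z_S$, and let $S_0$ be the sea whose centre is closest to $\phi$. Then
$$A-|z_S|\ge\sum_{p\in S\triangle S_0}|\cos(p-\phi)-\cos k_F|.$$
The $j$th momentum from an end of $S_0$, on either side, contributes at least $cj/N$. There are at most two exceptions, and exchanging these two gives another sea. Hence, for $n\ge N^2$,
$$\sum_{S\text{ not a sea}}\Big(\frac{|z_S|}A\Big)^{2n}\le CN\Big[\prod_{j\ge1}(1+e^{-cjn/N^2})^4-1\Big]\le CNe^{-cn/N^2}.$$

Expand $e^{-2A\ell}Z_\ell$ in powers of $U/A$ and $D/A$. The total degree is Poisson with mean $2A\ell\ge cN^2L^3$. The seas contribute
$$\tilde Z_\ell(\lambda,\lambda')=N\psi(\lambda)\psi(\lambda')\,p_\ell(|\lambda'|-|\lambda|).$$
By the preceding Hilbert–Schmidt bound, $\sum\psi(\lambda)\psi(\lambda')|e^{-2A\ell}Z_\ell-\tilde Z_\ell|$ is negligible. The sum runs over pairs modulo a common vertical shift.

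The product of $f_\ell(a,b)$ with the probability of $(a,b)$ is $\psi(a)\psi(b)e^{-4A\ell}(Z_\ell\,\mathcal O Z_\ell)(a,b)$, where $\mathcal O$ is the kernel representing $w_k$. Since $|\mathcal O|\psi\le CN\psi$, and likewise for the transpose, both factors $e^{-2A\ell}Z_\ell$ may be replaced by $\tilde Z_\ell$ with negligible total error.

For $k\ne0$, the kink, antikink and occupation parts of $\mathcal O$ each shift one momentum by $\pm k$. Connecting two seas in this way requires $|k|\ge2\pi\rho_0$. So $\tilde Z_\ell\mathcal O\tilde Z_\ell=0$. For $k=0$ we have $\mathcal O=U+D-2A$, and $\tilde Z_\ell\mathcal O\tilde Z_\ell=\varphi_\ell\tilde Z_{2\ell}$. This proves the first claim in $L^1$. It extends to $L^2$ because the fourth moments are moderate.

With $y=4A\ell$, Debye's expansion [17] gives, uniformly in $m$,
$$2\ell\,\varphi_\ell(m)=\sqrt{y^2+m^2}-y-\frac{y^2}{2(y^2+m^2)}+O(1/y).$$
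The remaining claims follow, with $|m|\le L\sqrt y$ as the good set. ∎

## IV. Correlations

Write $f_\ell(\tau)$ for $f_\ell$ evaluated on the columns at $\tau\pm\ell$ at time $0$. Let $\ell'\ge3\ell$ and $I=(\tau-\ell',\tau+\ell')$. By the Markov property, $\mathbb E[f_\ell(\tau)|\mathcal F_I]=f_{\ell'}(\tau)$. So for any $G\in L^2$,
$$\operatorname{Cov}\big(G,f_\ell(\tau)-f_{\ell'}(\tau)\big)=\mathbb E\operatorname{Cov}\big(G,f_\ell(\tau)\mid\mathcal F_I\big).\tag{17}$$
We sum (17) over scales, as in the second order Boltzmann–Gibbs principle of Gonçalves and Jara [18]. Each term is estimated by a version of Newman's covariance inequality [19] that tolerates bad pairs.

**Lemma 3.** *Let $F$ be $f_\ell(\tau)$ or $\varphi_\ell(\tau)$, and suppose that $F$ is $\theta$-regular. Then for $0\le s\le2t$ and moderate $\tau$,*
$$\sum_{x=1}^N\mathbb E\,\big|\operatorname{Cov}\big(h(x,0,s),F\mid\mathcal F_I\big)\big|\le CN\theta\ell'\,S_s(I)+\text{negligible}.$$

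*Proof.* Let $\lambda_0,\dots,\lambda_3$ be the columns at $\tau-\ell',\tau-\ell,\tau+\ell,\tau+\ell'$. We introduce an auxiliary chain on $(\lambda_1,\lambda_2)$. In it, $\lambda_i$ moves to a column $\lambda_i'$ differing by one box at rate
$$\frac{Z(\lambda_{i-1},\lambda_i')}{Z(\lambda_{i-1},\lambda_i)}+\frac{Z(\lambda_i',\lambda_{i+1})}{Z(\lambda_i,\lambda_{i+1})},$$
where each $Z$ has the appropriate length. The chain is reversible for the conditional law given $\mathcal F_I$. It preserves order because $Z$ is MTP$_2$.

The two terms are the initial jump rates of the bridges from $\lambda_i$ to its neighbours. So the total rate is a sum of jump densities, which grows at most linearly by (7). By (6), the sum $Y=|\lambda_1|+|\lambda_2|$ has drift
$$\frac{|\lambda_0|+|\lambda_3|-Y}{\ell'-\ell}.$$
As in Wilson's argument [20], the mean distance between two ordered copies therefore decays at rate $1/(\ell'-\ell)$. The spectral gap is thus at least $1/\ell'$.

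Let $g(\lambda_1,\lambda_2)$ be the conditional mean of $h(x,0,s)$, centred given $\mathcal F_I$. It is increasing. So is $\Phi=\int_0^\infty P_ug\,du$, where $P_u$ is the auxiliary semigroup. With $\mathcal E$ the Dirichlet form,
$$\operatorname{Cov}(g,F)=\mathcal E(\Phi,F),\qquad\mathcal E(\Phi,\Phi)\le\ell'\operatorname{Var}g .$$

Along every upward move $\Phi$ does not decrease and $Y$ increases by $1$. Hence the moves between good pairs contribute at most $\theta\mathcal E(\Phi,Y)=\theta\operatorname{Cov}(g,Y)$ in modulus.

Every other move has a bad endpoint. The total rate, the height $h(x,0,s)$, and the values of $F$ at a pair and its neighbours all have moderate moments; for $f_\ell$ use $|f_\ell|\le e_\ell+CN$ and (7). By the Cauchy–Schwarz inequality, the mean contribution of these moves is negligible. It remains to sum over $x$ and apply (9). ∎

Fix $\ell_0=e^{-C_0L}$ with $C_0$ large, and let $\bar w_k(\tau)=w_k([\tau-\ell_0,\tau+\ell_0])/2\ell_0$ at time $0$.

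**Lemma 4.** *For $0\le s\le2t$,*
$$\int\big|\operatorname{Cov}\big(V(0,s)-V(0,0),\bar w_0(\tau)\big)\big|\,d\tau\le L^C\big(N+\mathcal V_s(0)^{1/2}\big).\tag{18}$$
*If $N\ge L^{20}$ and $0<|k|\le k_0$, then also*
$$\int\big|\operatorname{Cov}\big(\hat h_k(0,s),\bar w_k(\tau)\big)\big|\,d\tau\le L^CN.\tag{19}$$

*Proof.* Let $G$ be the first argument of the covariance. It depends on the initial surface only in $[-2t,2t]$. The occupation numbers form a reversible chain in $\tau$ with gap $4\sin k_F\sin(\pi/N)$. So the range $|\tau|>R=2t+NL^3$ contributes negligibly.

Next we replace $\bar w_k$ by $f_{\ell_0}$. The kink part of $\bar w_k$ agrees with a function of the end columns unless the window contains at least two jumps. The occupation part does so unless it contains at least one. The number of jumps is Poisson with mean $4A\ell_0$, whence $\|\bar w_k-f_{\ell_0}\|_{4/3}\le CN^2\ell_0^{1/2}$. By Hölder's inequality the replacement costs at most $1$ if $C_0$ is large.

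Now telescope (17) from $\ell_0$ with $\ell'=3\ell$, until a scale in $[R,3R]$ is reached. If $N\ge L^{20}$, pass in a single step from the last scale below $N/L^3$ to $NL^3$. There are $O(L)$ steps. We apply Lemma 3 at time $s$ and, for the term $V(0,0)$, at time $0$. Since $\int S_s(I)\,d\tau=2\ell'$, a step contributes at most $CN\theta\ell'^2$ plus a negligible error.

For $\ell<NL^3$ this is at most $NL^C$. We use Lemma 1 if $N\ge L^{20}$, and (7) if $N<L^{20}$ and $k=0$. For $k\ne0$, what remains at scale $NL^3$ is negligible by Lemma 2. This proves (19).

For $k=0$ and $\ell\ge NL^3$, replace $f_\ell$ by $\varphi_\ell$. By the Cauchy–Schwarz inequality, the range $|\tau|\le6\ell$ contributes at most $C\mathcal V_s(0)^{1/2}$. For $|\tau|>6\ell$ the interval $I$ lies in $\{|\sigma|>3\ell\}$. By Lemmas 2 and 3 and (8), this range contributes at most
$$CL(N\ell)^{1/2}S_s(|\sigma|>3\ell)\le CL\Big(N\int|\sigma|\,S_s(d\sigma)\Big)^{1/2}\le CL\,\mathcal V_s(0)^{1/2}.$$
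At the last scale $\|\varphi_\ell\|_2\le C/R$, so the remainder contributes at most $C\mathcal V_s(0)^{1/2}$. ∎

## V. Surface fluctuations

Let $W(x,\tau,t)=\operatorname{Var}[h(x,\tau,t)-h(0,0,0)]$. Different Fourier modes in $x$ are uncorrelated. Hence $W=W^\parallel+W^\perp$, with
$$W^\parallel=\frac{\mathcal V_t(\tau)}{N^2},\qquad W^\perp=\frac2N\sum_{k\ne0}\operatorname{Re}\big[\Psi_k(0,0)-e^{ikx}\Psi_k(\tau,t)\big].\tag{20}$$
Here $\Psi_k(\tau,t)=N^{-1}\mathbb E[\hat h_k(\tau,t)\overline{\hat h_k(0,0)}]$. The case $N=\infty$ means the limit at fixed density, in which $W^\parallel=0$. The distance from the characteristic is
$$r(x,\tau,t)=\operatorname{dist}(x-v_ct,N\mathbb Z)+|\tau|,$$
read as $|x-v_ct|+|\tau|$ for $N=\infty$.

**Theorem.** *There are $C$ and $t_0$, depending only on $\rho_0$, such that the following holds for all $N\le\infty$ and $t\ge t_0$.*

*(a) One has $0\le W^\perp\le C\ln N$, and*
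$$\frac1t\int_t^{2t}\sup_{|x|,|\tau|\le t^2}\Big|W^\perp(x,\tau,s)-\frac1{\pi^2}\ln\min\big\{N,\ r(x,\tau,s)+\sqrt s\,\big\}\Big|\,ds\le C\ln\ln t .$$

*(b) For all $\tau$,*
$$W^\parallel\le C\Big(1+\frac{|\tau|}N\Big)+(\ln t)^C\Big(\frac t{N^2}\Big)^{2/3}.$$

*(c) If $t\ge N^2$, then for all $\tau$,*
$$W^\parallel\ge(\ln t)^{-C}\Big(\frac t{N^2}\Big)^{2/3}.$$

In a tilted state the variance is $W(x,\ \tau\cosh\vartheta+t\sinh\vartheta,\ t\cosh\vartheta+\tau\sinh\vartheta)$, so the Theorem covers every tilt.

We first prove the Theorem for finite $N$, with $L$ in place of $\ln t$ in the error terms. Subsection D removes this dependence on $N$.

### A. Upper bound for the zero mode

Put $G_s(\tau)=V(\tau,s)-V(\tau,0)$. Polarization and (8) give
$$\int\operatorname{Cov}\big(G_s(\tau),G_s(0)\big)\,d\tau=\int\big(\mathcal V_s(\tau)-2A|\tau|\big)\,d\tau=2A\int\sigma^2S_s(d\sigma).$$
The left side is unchanged if $G_s$ is averaged over a window in $\tau$. By (10), this average is the time integral of $\bar w_0$ plus a constant. Stationarity then yields the Green–Kubo formula
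$$A\int\sigma^2S_s(d\sigma)=\int_0^sds'\int\operatorname{Cov}\big(G_{s'}(0),\bar w_0(\tau)\big)\,d\tau .$$

Let $m_2=\sup_{s\le t}\int\sigma^2S_s(d\sigma)$, which is at most $t^2$. For $s\le t$ we have $\mathcal V_s(0)\le2A\sqrt{m_2}$. So (18) gives
$$m_2\le L^Ct\,\big(1+m_2^{1/4}N^{-1/2}\big),$$
and therefore
$$m_2\le L^C\big(t+t^{4/3}N^{-2/3}\big).\tag{21}$$
By (8), $W^\parallel\le C(|\tau|+\sqrt{m_2})/N$. This proves (b), since $L^C(t/N^2)^{1/2}\le1+L^{4C/3}(t/N^2)^{2/3}$.

### B. Lower bound for the zero mode

Let $t\ge N^2$ and $\xi=t^{2/3}N^{-1/3}$. Then $m_2\le L^C\xi^2$ and $(N\xi)^{3/2}=Nt$. Put $G=G_t(0)$ and
$$Q(\tau_1,\tau_2)=\big(V(\tau_2,0)-V(\tau_1,0)\big)^2 .$$
On $[\tau_1,\tau_2]$, the tilted state has density proportional to $e^{\vartheta(V(\tau_2,0)-V(\tau_1,0))}$ relative to the untilted one. Differentiating (4) twice at $\vartheta=0$ gives
$$\operatorname{Cov}\big(G,Q(\tau_1,\tau_2)\big)=2At\qquad(\tau_1\le-t,\ \tau_2\ge t).\tag{22}$$
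We show that most of this covariance comes from a window of length $\xi L^C$.

Let $\ell\ge\xi L^2$ and $-2\ell\le\tau_1\le0$. Put $X=V(\ell,0)-V(\tau_1,0)$ and $Y=V(2\ell,0)-V(\ell,0)$. Then
$$Q(\tau_1,2\ell)-Q(\tau_1,\ell)=2XY+Y^2 .$$
Given the initial surface to the left of $\ell$, this difference has constant mean. So its covariance with $G$ equals the mean of the conditional covariance.

Truncating $X$ and $Y$ at $\pm L\sqrt{N\ell}$ causes a negligible error. After truncation the difference is Lipschitz in $Y$ with constant $CL\sqrt{N\ell}$. Conditionally, $G$ and $Y$ are increasing in the surface to the right of $\ell$. By FKG, the covariance is therefore at most $CL\sqrt{N\ell}\,\operatorname{Cov}(G,Y)$ in modulus. By (8),
$$\operatorname{Cov}(G,Y)=2A\int_\ell^{2\ell}S_t\big((\sigma,\infty)\big)\,d\sigma\le\frac{2Am_2}\ell .$$

The left end of the window is treated in the same way. Thus doubling $\ell$ changes $\operatorname{Cov}(G,Q(-\ell,\ell))$ by at most $L^CNt\,(\xi/\ell)^{1/2}$.

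Start from $\ell_1=\xi L^{C'}$ and double until $\ell\ge t$. If $C'$ is large, the changes sum to at most $At$. Then (22) and the Cauchy–Schwarz inequality give
$$At\le\operatorname{Cov}\big(G,Q(-\ell_1,\ell_1)\big)\le C\,\mathcal V_t(0)^{1/2}N\ell_1 .$$
Hence $\mathcal V_t(\tau)\ge\mathcal V_t(0)\ge L^{-C}(Nt)^{2/3}$, which is (c).

### C. The other modes

At equal times, the particle–hole expansion used in [4] gives
$$\Psi_k(\tau,0)=\frac1{4N\sin^2(k/2)}\sum_{|p|<k_F<|p+k|}e^{-|\tau|(\varepsilon_p-\varepsilon_{p+k})},$$
with momenta taken in $(-\pi,\pi]$. Thus $\Psi_k(0,0)\le C/|k|$, and so $W^\perp\le C\ln N$. This settles (a) if $N<L^{20}$. From now on let $N\ge L^{20}$.

Put $v_F=2\sin k_F$. Let $\hat\Psi_k(q,s)$ be the Fourier transform of $\Psi_k$ in $\tau$, and let $\kappa=(k^2+q^2)^{1/2}$. For $0<|k|\le k_0$, the same formula and positive definiteness in $s$ yield
$$\Psi_k(\tau,0)=\frac{e^{-v_F|k\tau|}}{2\pi|k|}+O(1),\qquad|\hat\Psi_k(q,s)|\le\hat\Psi_k(q,0)\le C\kappa^{-2}.\tag{23}$$

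*Long waves persist.* Apply (10) to the earlier of the two factors in $\Psi_k$, and use (19). For $|q|\le1$ the window average multiplies the Fourier transform by a factor close to $1$. So there is a constant $C_1\ge1$ such that
$$\big|\hat\Psi_k(q,s)-e^{-iv_cs\sin k}\,\hat\Psi_k(q,0)\big|\le L^{C_1}s\qquad(0\le s\le2t).\tag{24}$$

*Short waves decay.* Write $\hat\Psi_k(q,s)=\int e^{i\omega s}\mu(d\omega)$ with $\mu\ge0$, and let $t^{-1/2}\le\kappa\le L^{-C_1}$. Fix a small $\delta=\delta(\rho_0)$. By (24),
$$\int\big(1-\cos[(\omega+v_c\sin k)s]\big)\,\mu(d\omega)\le L^{C_1}s .$$
Averaging over $0\le s\le2/(\delta\kappa)$ shows that $\mu$ has mass at most $CL^{C_1}/\kappa$ outside the band $|\omega+v_c\sin k|\le\delta\kappa$.

For almost every $q$, equation (5) implies
$$\big(q^2+16\sin^2(k/2)-\omega^2\big)^2\mu(d\omega)\le C\,d\omega .$$
Inside the band the bracket is at least $c\kappa^2$, because $4-v_c^2=v_F^2$. There $\mu$ has density at most $C\kappa^{-4}$ and mass at most $C\kappa^{-2}$. By Plancherel's theorem, the Fourier transform of this part has squared $L^2$ norm at most $C\kappa^{-6}$. Therefore
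$$\frac1t\int_t^{2t}|\hat\Psi_k(q,s)|\,ds\le C\kappa^{-3}t^{-1/2}+CL^{C_1}\kappa^{-1}.\tag{25}$$

*Summation.* Write the second term of (20), at a time $s\in[t,2t]$, as an integral of $e^{i(kx+q\tau)}\hat\Psi_k(q,s)$ with respect to $N^{-1}\sum_{k\neq0}\int dq/2\pi$. For this measure the set $\{\kappa\le a\}$ has mass at most $Ca^2$. Put $\kappa_0=(tL^{C_1})^{-1/2}$. The following bounds are uniform in $(x,\tau)$.

- The modes $|k|>k_0$ contribute $O(1)$.
- By (23), the ranges $\kappa\ge L^{-C_1}$ and $\kappa_0\le\kappa\le t^{-1/2}$ contribute $O(\ln L)$.
- By (25), the range between these two contributes $O(1)$ on average over $s$.
- For $\kappa\le\kappa_0$, (24) allows us to replace $\hat\Psi_k(q,s)$ by $e^{-iv_csk}\hat\Psi_k(q,0)$ at cost $O(1)$. Enlarging this disc to the strip $|k|\le\kappa_0$ also costs $O(1)$.

Up to these errors, (23) gives
$$\pi^2W^\perp=\ln N-\sum_{1\le j\le N\kappa_0/2\pi}\frac1j\cos\frac{2\pi j(x-v_cs)}N\;e^{-2\pi jv_F|\tau|/N}.$$
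Split the sum at $j=N/r$ and use summation by parts on the tail. The sum equals $\ln_+\big(N\min\{\kappa_0,1/r\}\big)+O(1)$. Since $\ln(1/\kappa_0)=\ln\sqrt s+O(\ln L)$, (a) follows.

### D. Wide cylinders and the plane

If $N\le t^{C_2}$ for a fixed $C_2$, then $L\le C\ln t$ and the proof is complete. For larger $N$, statement (c) is void, and (b) follows from the bound $W^\parallel\le C(|\tau|+t)/N$ given by (8). For (a) we compare with a ring of size $N'=\lfloor t^{C_2}\rfloor$ whose density $\rho'$ is within $1/N'$ of $\rho$. The comparison uses polynomial interpolation in $1/N$, an idea taken from [21].

Put $m=2t^2$ and $B=\{|x|,|\tau|\le m\}$. For $s\le2t$, the height $h(x,\tau,s)$ can be influenced across $j$ rows only through a time-like chain of Poisson points, one in each row. Such a chain exists with probability at most $2(4s^2)^j/(j!)^2$. So, outside an event of probability $e^{-t}$, each height difference in (a) is determined by the initial surface in $B$ and the Poisson points above $B$. Its fourth moment is at most $t^C$, uniformly in $N$.

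It therefore suffices to prove, for every event $E$ of the initial surface in $B$, that
$$|\mathbb P_{N,\rho}(E)-\mathbb P_{N',\rho'}(E)|\le m^C/N'+e^{-m},\tag{26}$$
with $C$ independent of $C_2$. For large $C_2$ the two variances then differ by at most $1$, and both zero mode terms are $O(1)$.

We use the following consequence of the Markov and Bernstein inequalities. Suppose that $F$ is analytic and bounded by $e^n$ within complex distance $1/n$ of a fixed real rectangle. Suppose also that $|F|\le2$ on an $n^{-C}$-dense subset of the rectangle. Then $|F|\le C$ within distance $n^{-C}$ of the rectangle. To see this, truncate the Chebyshev series of $F$ at degree $n^3$. Markov's inequality extends the bound from the dense subset to the rectangle, and Bernstein's growth estimate extends it to the neighbourhood.

The surface in $B$ is described by its kinks, its antikinks, and the occupied sites at $\tau=-m$. By Wick's theorem, their correlation functions are determinants built from the propagator
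$$g(x,\tau)=\frac1N\sum_p\big(1_{|p|<k_F}-1_{\tau<0}\big)e^{ipx-\tau\varepsilon_p},\qquad|g|\le1 .$$
For $N\ge m^{C_3}$ with $C_3\ge6$, and $|x|,|\tau|\le3m$, it is within $e^{-m^5}$ of
$$\tilde g=e^{2\tau\cos\pi\rho}\sum_{|j|\le m^5}I_j(-2\tau)\Big[\frac{\sin\pi\rho(x+j)}{N\sin(\pi(x+j)/N)}-1_{\tau<0}\,\delta_{x+j,0}\Big].$$

Regard $\tilde g$ as a function of $(m^{C_3}/N,\rho)\in[0,1]\times[\rho_0/2,1-\rho_0/2]$. It is analytic and bounded by $e^{Cm^5}$ on a fixed complex neighbourhood. The parameter values of actual rings are $Cm^{-C_3}$-dense. For large $C_3$, the interpolation statement gives $|\tilde g|\le C$ within distance $m^{-C}$ of the rectangle.

Insert $\tilde g$ into the inclusion–exclusion series for $\mathbb P(E)$. By Hadamard's inequality, the result is analytic and bounded by $e^{Cm^4}$ on this neighbourhood. At actual parameter values it is within $e^{-2m}$ of the true probability. A second use of the interpolation statement bounds it by $C$ on a neighbourhood of polynomially small width. Cauchy's estimate then bounds its gradient by $m^C$. This proves (26), including the limit $N=\infty$, and with it the Theorem. ∎

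Along the characteristic, the variance is thus $(2\pi^2)^{-1}\ln t+O(\ln\ln t)$ in the time average, as long as $t(\ln t)^C\le N^2$. In the plane the coefficient in every other direction is $\pi^{-2}$, twice as large, and this ratio is the dynamic exponent $z=2$. Beyond $t=N^2$ the variance grows with the one-dimensional KPZ exponent. The logarithmic errors are too large to resolve the $\sqrt{\ln t}$ correction to the diffusivity suggested by [10], and we have not identified limit distributions.
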